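\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\ve{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title{On an analyticity problem for the XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the free energies of the XY model in dimension $d\geq 3$ and of $U(1)$ lattice gauge theory in dimension $d\geq 4$ are analytic at low temperature.
\end{abstract}

\maketitle

\section{Introduction and Statement}

Let $\Lambda=(0,L)^d$. The cells of $\Lambda$ are those cells of the cubical lattice $\mathbb Z^d$ whose relative interior lies in $\Lambda$. Denote by $C^k$ the space of real $k$-forms supported on the cells of $\Lambda$, and by $\nabla:C^k\to C^{k+1}$ the coboundary. Fix $p\geq 0$, let $E$ be the set of $(p+1)$-cells of $\Lambda$, and put
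\begin{equation}
Z_\Lambda=\int \exp\Big(\sum_{e\in E}\beta_e\big(\cos(\nabla\theta)_e-1\big)\Big)\,d\theta ,
\end{equation}
where $d\theta$ is normalized Haar measure on $C^p$ modulo $2\pi$. For $p=0$ this is the XY model with aligned boundary spins. For $p=1$ it is $U(1)$ gauge theory with the Wilson action. When all $\beta_e$ equal a real number $\beta$, the free energy
\begin{equation}
f(\beta)=\lim_{L\to\infty}L^{-d}\log Z_\Lambda
\end{equation}
exists and does not depend on the boundary condition. For $d\geq p+3$ and large $\beta$ the model is in a massless phase, and the problem is whether $f$ is analytic there.

\noindent{\bf Theorem.}
{\it Let $d\geq p+3$. There is $b_0=b_0(d)$ such that for all $b\geq b_0$, all $L$ and all complex couplings $\beta_e$,
\begin{equation}\label{main}
Z_\Lambda\neq 0\quad\text{ whenever }\quad \max_e|\beta_e-b|\leq b/2 .
\end{equation}
The free energy extends holomorphically to each of the discs $|\beta-b|<b/2$, $b\geq b_0$. In particular it is real analytic on $[b_0,\infty)$.}

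\noindent{\bf Remarks}

\begin{enumerate}
\item
For discrete spins, analyticity at low temperature comes from a contour expansion. Here the spin waves are massless and the vortices interact through dipole forces of size $|x|^{-d}$, so the usual convergence criteria fail. Much is known for real $\beta$: long range order \cite{FSS}, the Coulomb phase of the gauge theory \cite{G,FS}, the asymptotic validity of the spin wave series \cite{BFLLS}, and the behavior of correlations, by renormalization \cite{Ba,BO} or, for the Villain action, by homogenization \cite{DW}. The closest results on analyticity concern the dipole gas and small gradient perturbations of the free field \cite{GK,BY}, and use the renormalization group. As far as we know, the analyticity of $f$ at low temperature was open for both models. Our proof has no iteration over length scales. It also covers the Villain action (take $\nu_e=0$ below).
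\medskip

\item
Fr\"ohlich and Pfister \cite{FP} showed that, at temperatures where $f$ is differentiable, the extremal translation invariant Gibbs states of the XY model are the rotations of a single state. This left a countable set of possible exceptions. By the Theorem there are none with $\beta\geq b_0$.
\medskip

\item
The main idea comes from Bourgain's paper \cite{B} on averaged Green's functions, developed further in \cite{KL,DLP}. Bourgain also faces a bounded but non-summable kernel and too many diagrams. He estimates whole operator products, uniformly over bounded multipliers. He then produces a constraint between the summation sites by inserting Steinhaus variables and applying a Poisson convolution, at a constant cost per site. In \S4 we treat a whole Boltzmann factor in this way, with Cauchy's formula in place of the Markov brothers' inequality. The outcome is a criterion for the absence of zeros which asks only for sup norm bounds on a complex domain. Two other applications of it are given in \S6.
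\medskip

\item
Several other ingredients are borrowed. The vortex representation is that of \cite{G,FS}. Writing even weights as mixtures of Gaussians is familiar from \cite{BFS}, and the XY model is viewed as a mixture of Villain models in \cite{AHPS}. The operator $K$ in \S4 is a variant of the Mayer--Montroll operator \cite{R}. Complex weights were represented by probability measures in the complex domain in \cite{S}. Lemma \ref{asano} is Asano's contraction \cite{A}.
\medskip

\item
We do not treat $d=p+2$ or non-abelian groups, and $b_0$ is far from the critical point.
\end{enumerate}

\section{The vortex expansion}

Constants $c,C,C_1,\dots$ depend on $d$ only, and $b\geq1$. The dot product is bilinear, $\|\nu\|$ is the total variation of a measure, and $z^X=\prod_{x\in X}z_x$. Set
$$
a=\tfrac1{200},\qquad \mathbb H=\{\lambda\in\mathbb C:\Re\lambda>2a\},\qquad \lambda_e^0=\beta_e/b ,
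$$
so that $|\lambda^0_e-1|\leq\frac12$.

Call a function Gevrey if its $n$-th derivative is bounded by $C^{n+1}n!^2$ for all $n$. Let $\psi$ be the convolution of $1_{[-\pi,\pi]}$ with an even Gevrey probability density supported in $[-\frac\pi2,\frac\pi2]$. Then
\begin{equation}\label{period}
e^{\beta_e(\cos y-1)}=\sum_{m\in\mathbb Z}u_e(y+2\pi m),\qquad u_e(y)=\psi(y)\,e^{\beta_e(\cos y-1)} .
\end{equation}

\begin{lemma}\label{mix}
There is a complex measure $\nu_e$ on the line $\Re\lambda=4a$ such that, with $\mu_e=\delta_{\lambda_e^0}+\nu_e$,
\begin{equation}\label{mixeq}
u_e(y)=\int e^{-b\lambda y^2/2}\mu_e(d\lambda)\quad(y\in\mathbb R),\qquad
\int e^{|\lambda|^{1/3}}|\nu_e|(d\lambda)\leq\ve(b),
\end{equation}
where $\ve(b)\to0$ as $b\to\infty$.
\end{lemma}

\begin{proof}
We use the variable $x=by^2/2$. The function
$$
U(x)=\exp\big(\beta_e(\cos\sqrt{2x/b}-1)\big)
$$
is entire. Since $1-\cos y\geq y^2/25$ for $|y|\leq 3\pi/2$, we have $|U(x)|\leq e^{-x/25}$ for $0\leq x\leq 9\pi^2b/8$. The exponent has bounded derivative for complex $|x|\leq 20b$. Hence Cauchy's estimate on unit discs gives $|U^{(n)}(x)|\leq Cn!\,e^{-x/25}$ for $-1\leq x\leq9\pi^2b/8$.

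Let $\tilde\psi(s)=\psi(\sqrt{2s})$ for $s\geq0$ and $\tilde\psi(s)=1$ for $s<0$. This function is Gevrey, because $\psi=1$ near $0$. Let $\chi$ be Gevrey, equal to $1$ on $[0,\infty)$ and to $0$ on $(-\infty,-1]$. Put
$$
h(x)=\chi(x)e^{4ax}\big(U(x)\tilde\psi(x/b)-e^{-\lambda^0_ex}\big)=\int e^{-i\tau x}g(\tau)\,d\tau .
$$
Then $|h^{(n)}(x)|\leq C^{n+1}n!^2e^{-x/50}$ for $x\geq-1$, and therefore $|g(\tau)|\leq Ce^{-c|\tau|^{1/2}}$. As $b\to\infty$ we have $h\to0$ pointwise, uniformly in $\lambda_e^0$. By dominated convergence $\|g\|_\infty\to0$. Take for $\nu_e$ the image of $g(\tau)d\tau$ under $\tau\mapsto4a+i\tau$.
\end{proof}

We need two facts about an open box with integer corners and longest side $l$. Its complex of forms is a tensor product of $d$ complexes $\mathbb Z^{n-1}\to\mathbb Z^n$, each injective with cokernel $\mathbb Z$. So it is exact in degrees $k<d$, over $\mathbb Z$ and over $\mathbb R$. In these degrees the Hodge Laplacian is, on each component, a sum of $d$ one-dimensional Laplacians, at least one of which is Dirichlet. Thus
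\begin{equation}\label{hodge}
4l^{-2}\leq\nabla\nabla^*+\nabla^*\nabla\leq4d\qquad(k<d).
\end{equation}
The hypothesis $d\geq p+3$ lets us use both facts for $k\leq p+2$.

Write $\doteq$ for equality up to a positive factor depending only on $\Lambda$ and $b$. Modulo $2\pi$, the form $\nabla\theta$ is Haar distributed on the torus of closed $(p+1)$-forms. Insert \eqref{period} and group the integer forms $m$ according to $q=\nabla m$. This gives
\begin{equation}\label{unfold}
Z_\Lambda\doteq\sum_q\int_{\{y\in C^{p+1}:\ \nabla y=2\pi q\}}\ \prod_eu_e(y_e)\,dy ,
\end{equation}
where $q$ runs over the integer points of the space $\mathcal C=\nabla C^{p+1}$ of closed $(p+2)$-forms.

For $\lambda\in\mathbb H^E$ define
\begin{equation}
M=\operatorname{diag}(\lambda_e)-\frac a{4d}\nabla^*\nabla\ \text{ on }C^{p+1},\qquad Q=\nabla M^{-1}\nabla^*\ \text{ on }\mathcal C .
\end{equation}
These are complex symmetric matrices. By \eqref{hodge}, $\Re M\geq a$. Hence $\Re M^{-1}>0$, and $\Re Q>0$ since $\nabla^*$ is injective on $\mathcal C$. When $\nabla y=2\pi q$,
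$$
\frac b2\sum_e\lambda_ey_e^2=\frac b2\,y\cdot My+\sigma\|q\|_2^2,\qquad\sigma=\frac{\pi^2ab}{2d}.
$$
Fourier inversion on $\mathcal C$ gives
\begin{equation}\label{dual}
\int_{\nabla y=2\pi q}e^{-\frac b2y\cdot My}dy\doteq(\det M)^{-1/2}\int_{\mathcal C}e^{-\frac12\phi\cdot Q\phi+2\pi i\sqrt b\,q\cdot\phi}\,d\phi .
\end{equation}

Call two $(p+2)$-cells adjacent if they are faces of a common $(p+3)$-cell. A \emph{loop} is a nonzero integer form $\gamma\in\mathcal C$ with connected support, taken up to sign. Put $|\gamma|=\|\gamma\|_2^2$ and $v_\gamma=2\pi\sqrt b\,\gamma$. At most $C^n$ loops with $|\gamma|=n$ contain a given cell. A set of loops is \emph{compatible} if their supports are pairwise disjoint and non-adjacent. The restriction of a closed form to a component of its support is closed. So the forms $q$ in \eqref{unfold} correspond bijectively to compatible sets of loops with a choice of signs.

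For any finite set $\Gamma$ of loops, compatible or not, let
\begin{equation}
W_\Gamma(\lambda)=(\det M)^{-1/2}\int_{\mathcal C}e^{-\frac12\phi\cdot Q\phi}\prod_{\gamma\in\Gamma}\cos(v_\gamma\cdot\phi)\,d\phi .
\end{equation}
By \eqref{dual}, these functions are bounded on $\mathbb H^E$ by a constant depending only on $\Lambda$ and $b$. Insert \eqref{mixeq} in \eqref{unfold}, where everything converges absolutely, and sum over the signs. With $\mu=\prod_e\mu_e$ we get
\begin{equation}\label{expansion}
Z_\Lambda\doteq\sum_{\Gamma\text{ compatible}}\ \prod_{\gamma\in\Gamma}\big(2e^{-\sigma|\gamma|}\big)\int W_\Gamma\,d\mu .
\end{equation}

The heart of the matter is the following statement, in which compatibility plays no role.

\begin{lemma}\label{goal}
Let $b$ be large enough in terms of $d$, and let $\mathcal L$ be a finite set of loops. Then
\begin{equation}\label{goaleq}
\sum_{\Gamma\subset\mathcal L}w^\Gamma\int W_\Gamma\,d\mu\neq0\quad\text{ for }\quad|w_\gamma|\leq b^{-16}e^{-C|\gamma|}.
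\end{equation}
\end{lemma}

To restore compatibility we use

\begin{lemma}\label{asano}
If $\sum_X A_Xz^X\neq0$ for $|z_x|\leq R_x$, and $\sum_X A'_Xz^X\neq0$ for $|z_x|\leq R'_x$, then $\sum_X A_XA'_Xz^X\neq0$ for $|z_x|\leq R_xR'_x$.
\end{lemma}

\begin{proof}
Rescale all radii to $1$. If $A+Bz+Cz'+Dzz'$ has no zero on the closed bidisc, then setting $z'=z$ shows that $|D|<|A|$. So $A+Dz$ has no zero on the closed disc. Apply this to the product of the two polynomials, written in variables $z$ and $z'$, for one pair $(z_x,z'_x)$ after another.
\end{proof}

Let us deduce the Theorem. By the Koteck\'y--Preiss criterion \cite{KP}, the sum of $w^\Gamma$ over compatible $\Gamma\subset\mathcal L$ is nonzero provided that for every $\gamma$
$$
\sum_{\gamma'\text{ equal to or incompatible with }\gamma}|w_{\gamma'}|e^{|\gamma'|}\leq|\gamma| .
$$
This holds for $|w_\gamma|\leq e^{-C|\gamma|}$. Since $\sigma$ is proportional to $b$, Lemmas \ref{goal} and \ref{asano} give, for $b\geq b_0$,
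$$
\sum_{\Gamma\subset\mathcal L\text{ compatible}}\ \prod_{\gamma\in\Gamma}\big(2\xi e^{-\sigma|\gamma|}\big)\int W_\Gamma\,d\mu\neq0\qquad(|\xi|\leq2).
$$
As $\mathcal L$ increases to the set of all loops, these functions of $\xi$ converge uniformly, and their value at $\xi=0$ does not change. By Hurwitz's theorem the limit does not vanish at $\xi=1$. In view of \eqref{expansion}, this is \eqref{main}.

Now take $\beta_e=\beta$. The functions $L^{-d}\log Z_\Lambda$ are holomorphic on $|\beta-b|<b/2$. They have nonpositive real part and converge on the real diameter. By the theorems of Montel and Vitali they converge on the whole disc to a holomorphic function.

Sections 3--5 prove Lemma \ref{goal}.

\section{An operator inequality}

We never estimate the interaction between two loops. Instead we bound all loops together by the quadratic form $\Re Q$.

For each loop fix an open box $B_\gamma\subset\Lambda$, with integer corners and sides at most $C|\gamma|$, containing the cells of $\gamma$. We also write $B_\gamma$ for its set of $(p+1)$-cells, so $|B_\gamma|\leq C|\gamma|^d$. For every $e$ and $n$,
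\begin{equation}\label{count}
\#\{\gamma:\ |\gamma|=n,\ e\in B_\gamma\}\leq C^n .
\end{equation}
For $\lambda\in\mathbb H^E$ put
\begin{equation}\label{ell}
m_\gamma(\lambda)=\max_{e\in B_\gamma}|\lambda_e|,\qquad\ell_\gamma(\lambda)=b^{1/2}e^{C_1|\gamma|}m_\gamma(\lambda).
\end{equation}

\begin{lemma}\label{coerc}
If $C_1$ is large enough, then $\ell_\gamma\geq1$ and
\begin{equation}\label{coerceq}
\sum_\gamma\ell_\gamma(\lambda)^{-2}(v_\gamma\cdot\phi)^2\leq\Re\ \phi\cdot Q(\lambda')\phi
\end{equation}
for all $\phi\in\mathcal C$ and all $\lambda,\lambda'\in\mathbb H^E$ with $|\lambda'_e|\leq2|\lambda_e|$ for every $e$.
\end{lemma}

\begin{proof}
The first claim is clear from $m_\gamma\geq 2a$. Let $k=\nabla^*\phi$ and $y=M(\lambda')^{-1}k$. As $k$ is real,
$$
\Re\ \phi\cdot Q(\lambda')\phi=\Re\ \bar k\cdot y\geq a\|y\|_2^2 .
$$
Also $k_e/\lambda'_e=y_e-\frac a{4d\lambda'_e}(\nabla^*\nabla y)_e$, so this vector has norm at most $2\|y\|_2$. Hence
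\begin{equation}\label{lower}
\Re\ \phi\cdot Q(\lambda')\phi\geq\frac a{16}\sum_e\frac{k_e^2}{|\lambda_e|^2}.
\end{equation}
By exactness and \eqref{hodge} in $B_\gamma$, we can write $\gamma=\nabla\alpha_\gamma$ with $\alpha_\gamma$ supported in $B_\gamma$ and $\|\alpha_\gamma\|_2^2\leq C|\gamma|^3$. Then $\gamma\cdot\phi=\alpha_\gamma\cdot k$, and
$$
\ell_\gamma^{-2}(v_\gamma\cdot\phi)^2\leq C|\gamma|^3e^{-2C_1|\gamma|}\sum_{e\in B_\gamma}\frac{k_e^2}{|\lambda_e|^2}.
$$
Sum over $\gamma$ using \eqref{count}, and compare with \eqref{lower}.
\end{proof}

\section{Use of Steinhaus variables}

This section does not refer to the model. Let $I$ be a finite set and $\mathbb D$ the open unit disc. The point of the next lemma is that nothing in it depends on $|I|$, and that $F$ need not have a summable expansion into local terms.

\begin{lemma}\label{key}
Let $F$ be holomorphic on $\mathbb D^I$ with
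\begin{equation}\label{bloch}
(1-|t_x|^2)\,|\partial_xF(t)|\leq2\qquad(x\in I,\ t\in\mathbb D^I).
\end{equation}
Let $0<\eta_x\leq1$, and let $\pi_x$ be complex measures of total mass $1$, supported in $|s|\leq1-\eta_x$, with
\begin{equation}\label{small}
\int|s|\,|\pi_x|(ds)\leq(\eta_x/8)^5 .
\end{equation}
Put $\pi=\prod\pi_x$. Then $\int e^Fd\pi\neq0$, and every holomorphic $G$ on $\mathbb D^I$ satisfies
\begin{equation}\label{avg}
\Big|\int Ge^Fd\pi\Big|\leq\sup|G|\ \Big|\int e^Fd\pi\Big| .
\end{equation}
\end{lemma}

\begin{proof}
For $X\subset I$, write $(s_X,t)$ for the point with coordinates $s_x$ on $X$ and $t_x$ off $X$. Let
$$
G_X(s)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}G(s_Y,0).
$$
Then $G=\sum_XG_X$, and $G_X$ depends only on $s_X$. Define the holomorphic function
\begin{equation}\label{K}
KG(t)=\sum_{X\subset I}\int G_X(s)\,e^{F(s_X,t)-F(t)}\prod_{x\in X}\pi_x(ds_x).
\end{equation}
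Since each $\pi_x$ has mass $1$,
\begin{equation}\label{inv}
\int(KG)\,e^Fd\pi=\int G\,e^Fd\pi .
\end{equation}
Let $r_x=1-\eta_x/2$ and $\rho_x=1-\eta_x/4$, and let $P_r\subset P_\rho$ be the closed polydiscs with these radii. We claim that
\begin{equation}\label{claim}
KG(P_\rho)\subset\text{ convex hull of }G(P_r).
\end{equation}

Fix $t\in P_\rho$. The exponential in \eqref{K} couples the sites of $X$. We first write it as an average of products over these sites. Put $\varphi_x(w)=(t_x+w)/(1+\bar t_xw)$. The function $\tilde F(w)=F\big((\varphi_x(w_x))_x\big)$ again satisfies \eqref{bloch}, and
$$
\tilde F(w)-\tilde F(0)=\sum_xg_x(w),\qquad g_x(w)=w_x\int_0^1\partial_x\tilde F(\tau w)\,d\tau .
$$
Each $g_x$ is holomorphic, vanishes when $w_x=0$, and obeys
\begin{equation}\label{gx}
e^{|g_x(w)|}\leq\frac{1+|w_x|}{1-|w_x|}.
\end{equation}
For $s$ in the support of $\pi_x$,
$$
1-|\varphi_x^{-1}(s)|^2=\frac{(1-|s|^2)(1-|t_x|^2)}{|1-\bar t_xs|^2}\geq\frac{\eta_x^2}{16},
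$$
so $|\varphi_x^{-1}(s)|\leq1-\eta_x^2/32$.

Let $\zeta_x$, $x\in I$, be independent and uniformly distributed on the circles $|\zeta_x|=1-\eta_x^2/64$. Apply Cauchy's formula to $\prod_{x\in X}e^{g_x}$ at the point with coordinates $\varphi_x^{-1}(s_x)$ on $X$ and $0$ off $X$. The Cauchy kernels of the sites off $X$ equal $1$. Thus
\begin{equation}\label{factor}
e^{F(s_X,t)-F(t)}=\mathbb E_\zeta\prod_{x\in X}p_x(s_x),\qquad p_x(s)=\frac{e^{g_x(\zeta)}}{1-\varphi_x^{-1}(s)/\zeta_x}.
\end{equation}
The multipliers $p_x$ do not depend on $X$, and \eqref{gx} gives $|p_x|\leq2^{13}\eta_x^{-4}$.

We may now perform the sum over $X$ in \eqref{K}. It gives $KG(t)=\mathbb E_\zeta\big(\bigotimes_xA_x\big)G$, where $A_x$ acts on holomorphic functions of one variable by
$$
A_xh=h(0)+\int\big(h(s)-h(0)\big)p_x(s)\,\pi_x(ds).
$$
Testing on monomials shows that $A_x$ has the Poisson representation
\begin{equation}\label{poisson}
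A_xh=\int_0^{2\pi}h(r_xe^{i\vartheta})\Big[1+2\Re\int\frac{s\,p_x(s)}{r_xe^{i\vartheta}-s}\,\pi_x(ds)\Big]\frac{d\vartheta}{2\pi}.
\end{equation}
By \eqref{small}, the inner integral has modulus at most
$$
(2/\eta_x)\cdot2^{13}\eta_x^{-4}\cdot(\eta_x/8)^5=\tfrac12 .
$$
So the bracket is a probability density. Hence $KG(t)$ is an average of values of $G$ on $P_r$, which proves \eqref{claim}.

Let $\kappa=\max_xr_x/\rho_x<1$. For $s,s'\in P_r$, apply the Schwarz lemma to $\xi\mapsto G(\xi s/\kappa)-G(\xi s'/\kappa)$. This gives $\operatorname{diam}G(P_r)\leq\kappa\operatorname{diam}G(P_\rho)$. By \eqref{claim}, the convex hulls of the sets $K^nG(P_\rho)$ therefore decrease to a single point $\langle G\rangle$, and $|\langle G\rangle|\leq\sup_{P_\rho}|G|$. As $\pi$ is supported in $P_\rho$, \eqref{inv} yields
$$
\int Ge^Fd\pi=\langle G\rangle\int e^Fd\pi .
$$
This proves \eqref{avg}. For $G=e^{-F}$ the left side is $1$, so $\int e^Fd\pi\neq0$.
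\end{proof}

We will use the lemma on half-planes.

\begin{lemma}\label{half}
Let $\omega_x>0$ and $L_x\geq2$. Let $F$ be holomorphic on $\prod_x\{\Re t_x>-\omega_x\}$, with $|\partial_xF|\leq(\omega_x+\Re t_x)^{-1}$. Let $\varrho_x$ be complex measures with
$$
\operatorname{supp}\varrho_x\subset\{t:\ \omega_x+\Re t\geq\omega_x/L_x,\ |t|\leq L_x\omega_x\},\qquad\|\varrho_x\|\leq2^{-21}L_x^{-15}.
$$
Then both conclusions of Lemma \ref{key} hold on this domain for $\pi=\prod_x(\delta_0+\varrho_x)$.
\end{lemma}

\begin{proof}
The substitution $s=t/(2\omega_x+t)$ maps the half-plane onto $\mathbb D$ and turns the hypothesis on $F$ into \eqref{bloch}. On the support of $\varrho_x$,
$$
1-|s|^2=\frac{4\omega_x(\omega_x+\Re t)}{|2\omega_x+t|^2}\geq L_x^{-3}.
$$
Take $\eta_x=L_x^{-3}/2$ and divide $\delta_0+\varrho_x$ by its total mass.
\end{proof}

The measures of Lemma \ref{mix} are not compactly supported. This is dealt with by giving each dyadic piece a variable of its own.

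\begin{lemma}\label{tail}
There is an absolute constant $c_0>0$ with the following property. Let $\Phi$ be bounded, holomorphic and nowhere zero on $\mathbb H^E$, with
\begin{equation}\label{logder}
|\partial_e\log\Phi(\lambda)|\leq(\Re\lambda_e-2a)^{-1}\qquad(e\in E).
\end{equation}
Let $\nu'_e$ be complex measures on the line $\Re\lambda=4a$ with $\int(1+|\Im\lambda|)^{31}d|\nu'_e|\leq c_0$. Then
$$
\int\Phi\ d\prod_e(\delta_{\lambda^0_e}+\nu'_e)\neq0 .
$$
\end{lemma}

\begin{proof}
Fix an integer $J$ and substitute
$$
\lambda_e=\lambda_e^0+t_{e,*}+\sum_{j=0}^Jt_{e,j},
$$
where the new variables range over half-planes with $\omega_{e,*}=\Re\lambda_e^0-3a$ and $\omega_{e,j}=a2^{-j-1}$. Then $\Re\lambda_e-2a$ exceeds the sum of the positive numbers $\omega+\Re t$ attached to $e$. So $F=\log\Phi$ satisfies the hypothesis of Lemma \ref{half}.

Let $\varrho_{e,*}$ be the unit mass at $4a-\lambda^0_e$. Let $\varrho_{e,j}$ be the restriction of $\nu'_e$ to $2^j\leq1+|\Im\lambda|<2^{j+1}$, translated by $-4a$ onto the imaginary axis. Then $\|\varrho_{e,j}\|\leq c_02^{-31j}$. The support condition holds with $L_{e,*}=300$ and $L_{e,j}=4^{j+1}/a$. Hence, for an absolute constant $c>0$,
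$$
\int\Phi\ d\prod_x(\delta_0+z_x\varrho_x)\neq0\quad\text{ for }\quad|z_{e,*}|\leq c,\quad|z_{e,j}|\leq c2^j/c_0 .
$$
On the other hand,
$$
\prod_e\Big(1+z_{e,*}\sum_jz_{e,j}\Big)\neq0\quad\text{ for }\quad|z_{e,*}|\leq1/c,\quad|z_{e,j}|\leq c2^{-j-2}.
$$
Take $c_0=c^2/8$, apply Lemma \ref{asano}, and set $z_{e,*}=1$, $z_{e,j}=\xi$. We obtain
$$
\int\Phi\ d\prod_e\big(\delta_{\lambda^0_e}+\xi\,1_{\{1+|\Im\lambda|<2^{J+1}\}}\nu'_e\big)\neq0\qquad(|\xi|\leq2).
$$
The value at $\xi=0$ is $\Phi(\lambda^0)\neq0$. Let $J\to\infty$ and use Hurwitz's theorem.
\end{proof}

\section{Summation of the expansion}

Fix a finite set $\mathcal L$ of loops. All sums and products over $\gamma$ are now restricted to $\mathcal L$. We first sum over the loops at fixed $\lambda\in\mathbb H^E$. Let
$$
\Phi(\lambda,z)=\sum_{\Gamma\subset\mathcal L}z^\Gamma W_\Gamma(\lambda)=(\det M)^{-1/2}\int_{\mathcal C}e^{-\frac12\phi\cdot Q\phi}\prod_\gamma\big(1+z_\gamma\cos(v_\gamma\cdot\phi)\big)\,d\phi .
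$$

\begin{lemma}\label{loops}
If $|z_\gamma|\leq2^{-38}\ell_\gamma(\lambda)^{-32}$ for all $\gamma$, then $\Phi(\lambda,z)\neq0$ and
\begin{equation}\label{der1}
|\partial_{\lambda_e}\log\Phi(\lambda,z)|\leq\tfrac12(\Re\lambda_e-2a)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that a cosine is a mixture of Gaussians at polynomial cost. Let $\ell\geq1$ and $h(x)=\cos(\ell\sqrt{2x})$. This function is entire, with $|h^{(n)}(0)|=\ell^{2n}/(2n-1)!!$. So $\hat h(\tau)=\sum_nh^{(n)}(0)\tau^{-n-1}$ is holomorphic for $\tau\neq0$, and
$$
h(x)=\frac1{2\pi i}\oint e^{\tau x}\hat h(\tau)\,d\tau
$$
along any contour around the origin. For $|\tau|=2\ell^2$ the series gives $|\hat h|\leq\ell^{-2}$. For $\Re\tau>0$ the function $\hat h$ is the Laplace transform of $h$, so $|\hat h|\leq1/\Re\tau$. Integrate along the boundary of $\{\Re\tau\leq\frac12,\ |\tau|\leq2\ell^2\}$ and put $t=-\tau$. This gives a measure $\varrho^\ell$ with
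\begin{equation}\label{cos}
\cos(\ell y)=\int e^{-ty^2/2}\varrho^\ell(dt),\quad\|\varrho^\ell\|\leq4\ell^2,\quad\operatorname{supp}\varrho^\ell\subset\{\Re t\geq-\tfrac12,\ |t|\leq2\ell^2\}.
\end{equation}

Fix $\lambda$, write $\ell_\gamma=\ell_\gamma(\lambda)$, and let $\lambda'$ be as in Lemma \ref{coerc}. Put $T=\sum_\gamma t_\gamma\ell_\gamma^{-2}\,v_\gamma\otimes v_\gamma$. If $\Re t_\gamma>-1$ for all $\gamma$, then $\Re(Q(\lambda')+T)>0$ by \eqref{coerceq}. By \eqref{cos} and Gaussian integration,
$$
\Phi(\lambda',z)\doteq\int e^{F(\lambda',t)}\prod_\gamma\big(\delta_0+z_\gamma\varrho^{\ell_\gamma}\big)(dt_\gamma),
$$
where $F$ is holomorphic and
$$
e^{-2F}=\det M(\lambda')\,\det\big(Q(\lambda')+T\big)=\det\begin{pmatrix}M(\lambda')&\nabla^*\\-\nabla&T\end{pmatrix}.
$$
This determinant is affine in each $t_\gamma$, and it has no zero with $\Re t_\gamma>-1$. Hence $|\partial_{t_\gamma}F|\leq\frac12(1+\Re t_\gamma)^{-1}$. Lemma \ref{half} applies with $\omega_\gamma=1$ and $L_\gamma=2\ell_\gamma^2$, and shows that $\Phi\neq0$.

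The determinant is also affine in $\lambda'_e$. With the other coordinates equal to those of $\lambda$, it has no zero in the disc $|\lambda'_e-\lambda_e|<\Re\lambda_e-2a$. So $G(t)=\partial_{\lambda_e}F(\lambda,t)$ is bounded by the right side of \eqref{der1}. Now use \eqref{avg}.
\end{proof}

Lemma \ref{tail} does not yet apply, because the admissible size of $z_\gamma$ decreases when some $\lambda_e$ with $e\in B_\gamma$ is large. We therefore divide $z_\gamma$ by a polynomial in $\lambda$, and recover this polynomial afterwards from the measure $\mu$.

Put $N_\gamma=32|B_\gamma|$ and $K_\gamma=e^{C_2|\gamma|}$. By \eqref{count} we may choose $C_2$ so that
\begin{equation}\label{Kgamma}
\sum_{\gamma:\ e\in B_\gamma}(N_\gamma/K_\gamma)^{1/3}\leq\tfrac1{200}\qquad(e\in E).
\end{equation}
For $n\in\mathbb C$ let
$$
H_\gamma(n,\lambda)=\prod_{e\in B_\gamma}\Big(1+n\,\frac{\lambda_e-\lambda_e^0}{K_\gamma}\Big)^{32}.
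$$
When $n=1$ and $\lambda\in\mathbb H^E$, each bracket has modulus at least $1-2/K_\gamma$. It also has modulus at least $|\lambda_e|/2K_\gamma$, since the angle between $\lambda_e$ and $K_\gamma-\lambda_e^0$ is at most $2\pi/3$. Therefore
\begin{equation}\label{Hlow}
|H_\gamma(1,\lambda)|\geq\max\Big(\frac12,\ \frac{m_\gamma(\lambda)}{4K_\gamma}\Big)^{32}.
\end{equation}
Define
$$
\tilde\Phi(\lambda,w)=\Phi(\lambda,z),\qquad z_\gamma=w_\gamma/H_\gamma(1,\lambda),
$$
and suppose that $|w_\gamma|\leq R_\gamma=b^{-16}e^{-C_3|\gamma|}$. If $C_3$ is large, \eqref{ell} and \eqref{Hlow} give
$$
|z_\gamma|\leq K_\gamma^{-1}\,2^{-38}\ell_\gamma(\lambda)^{-32}\quad\text{ for all }\lambda\in\mathbb H^E .
$$
So $\tilde\Phi(\cdot,w)$ has no zero on $\mathbb H^E$, by Lemma \ref{loops}. It is bounded, by \eqref{Hlow} and the boundedness of the $W_\Gamma$.

Moreover, $\Phi$ is affine in $z_\gamma$, and it stays nonzero when $z_\gamma$ is multiplied by any number of modulus at most $K_\gamma$. Hence $|z_\gamma\partial_{z_\gamma}\log\Phi|\leq2/K_\gamma$. By the chain rule, \eqref{der1} and \eqref{Kgamma},
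$$
|\partial_{\lambda_e}\log\tilde\Phi|\leq\frac1{2(\Re\lambda_e-2a)}+\sum_{\gamma:\ e\in B_\gamma}\frac2{K_\gamma}\cdot\frac{32}{|K_\gamma+\lambda_e-\lambda_e^0|}\leq\frac1{\Re\lambda_e-2a}.
$$
Thus $\tilde\Phi(\cdot,w)$ satisfies \eqref{logder}.

Next consider, for complex $|n_\gamma|\leq N_\gamma$,
\begin{equation}\label{Psi}
\Psi(n,w)=\int\tilde\Phi(\lambda,w)\prod_\gamma H_\gamma(n_\gamma,\lambda)\ d\mu(\lambda)=\int\tilde\Phi(\cdot,w)\ d\prod_e(\delta_{\lambda^0_e}+\nu'_e),
\end{equation}
where
$$
\nu'_e(d\lambda)=\prod_{\gamma:\ e\in B_\gamma}\Big(1+n_\gamma\frac{\lambda-\lambda_e^0}{K_\gamma}\Big)^{32}\nu_e(d\lambda).
$$
Since $1+x\leq\exp(3x^{1/3})$ for $x\geq0$, \eqref{Kgamma} bounds the last product by $\exp(\frac12|\lambda-\lambda_e^0|^{1/3})$. By Lemma \ref{mix}, the measures $\nu'_e$ satisfy the hypothesis of Lemma \ref{tail} once $b$ is large. We conclude that
\begin{equation}\label{Psinz}
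\Psi(n,w)\neq0\quad\text{ for }\quad|n_\gamma|\leq N_\gamma,\quad|w_\gamma|\leq R_\gamma .
\end{equation}

Finally we set $n_\gamma=1$ when $\gamma$ is present and $n_\gamma=0$ when it is absent. Fix $\gamma$ and the variables belonging to the other loops. Then
$$
\Psi=A(n_\gamma)+w_\gamma B(n_\gamma),
$$
with polynomials $A,B$ of degree at most $N_\gamma$. By \eqref{Psinz}, $|B(1)|\leq|A(1)|/R_\gamma$, and $A$ has no zero in $|n_\gamma|\leq N_\gamma$. Factoring $A$, we find
$$
|A(1)|\leq(1+1/N_\gamma)^{N_\gamma}|A(0)|<3|A(0)| .
$$
Hence $A(0)+w_\gamma B(1)\neq0$ for $|w_\gamma|\leq R_\gamma/3$.

Replacing $\Psi$ by $A(0)+w_\gamma B(1)$ does not raise its degree in any other variable, so we may repeat this step for every loop of $\mathcal L$. As $H_\gamma(0,\lambda)=1$, the coefficient of $w^\Gamma$ in the final polynomial is
$$
\int\frac{W_\Gamma(\lambda)}{\prod_{\gamma\in\Gamma}H_\gamma(1,\lambda)}\prod_{\gamma\in\Gamma}H_\gamma(1,\lambda)\ d\mu(\lambda)=\int W_\Gamma\,d\mu .
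$$
Thus the polynomial in \eqref{goaleq} has no zero with $|w_\gamma|\leq R_\gamma/3$. This proves Lemma \ref{goal}, and with it the Theorem.\qed

\section{Two other applications}

Lemma \ref{key} also gives zero-free regions for Ising models and permanents in terms of the operator norm $\|\cdot\|$ on $\ell^2$. The regions in \cite{Bar,BB} are defined by absolute row sums, which may be $\sqrt N$ times larger. For real Ising couplings, a small operator norm is known to imply a logarithmic Sobolev inequality \cite{BaBo}. We have not tried to optimize the constant.

\begin{lemma}
Let $J$ be a complex $N\times N$ matrix with $\|J\|\leq10^{-5}$. Then $\operatorname{per}(1+J)\neq0$. If $J$ is symmetric, then also $\sum_{s\in\{\pm1\}^N}e^{\frac12s\cdot Js}\neq0$.
\end{lemma}

\begin{proof}
Let $a_n\in[0,1]$ for $n\geq1$. Then $1+2\sum_na_n3^{-n}\cos n\vartheta$ is a probability density for $d\vartheta/2\pi$, under which $\xi=3e^{i\vartheta}$ has moments $\mathbb E\xi^n=a_n$. Let $\Xi$ be the diagonal matrix formed by independent copies $\xi_1,\dots,\xi_N$.

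Take first $a_1=1$ and $a_n=0$ for $n\geq2$. By MacMahon's master theorem, $\mathbb E\det(1-\Xi J)^{-1}$ is the sum of the principal subpermanents of $J$. This sum is $\operatorname{per}(1+J)$.

Take next $a_n=1/(2n-1)!!$ and $J$ symmetric. For small positive $\xi_x$, the function $\det(1-\Xi J)^{-1/2}$ is the mean of $e^{\frac12g\cdot Jg}$ over independent centered Gaussians $g_x$ of variance $\xi_x$. Its power series thus arises from that of $e^{\frac12g\cdot Jg}$ by replacing $g_x^{2n}$ with $(2n-1)!!\,\xi_x^n$ and odd powers with $0$. Hence
$$
\mathbb E\det(1-\Xi J)^{-1/2}=2^{-N}\sum_se^{\frac12s\cdot Js}.
$$

In both cases put $t_x=10^{-5}\xi_x$ and $F(t)=-\alpha\log\det(1-10^5\operatorname{diag}(t)J)$, with $\alpha=1$ or $\frac12$. The determinant is affine in each $t_x$ and has no zero on $\mathbb D^N$, so \eqref{bloch} holds. Condition \eqref{small} holds with $\eta_x=1-3\cdot10^{-5}$. Lemma \ref{key} gives $\mathbb Ee^F\neq0$.
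\end{proof}

\begin{thebibliography}{BFLLS}

\bibitem[AHPS]{AHPS} M.~Aizenman, M.~Harel, R.~Peled, J.~Shapiro, \emph{Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models}, arXiv:2110.09498.

\bibitem[A]{A} T.~Asano, \emph{Theorems on the partition functions of the Heisenberg ferromagnets}, J. Phys. Soc. Japan 29 (1970), 350--359.

\bibitem[Ba]{Ba} T.~Balaban, \emph{A low temperature expansion for classical $N$-vector models. I}, Comm. Math. Phys. 167 (1995), 103--154.

\bibitem[BO]{BO} T.~Balaban, M.~O'Carroll, \emph{Low temperature properties for correlation functions in classical $N$-vector spin models}, Comm. Math. Phys. 199 (1999), 493--520.

\bibitem[Bar]{Bar} A.~Barvinok, \emph{Computing permanents of complex diagonally dominant matrices and tensors}, Israel J. Math. 232 (2019), 931--945.

\bibitem[BB]{BB} A.~Barvinok, N.~Barvinok, \emph{More on zeros and approximation of the Ising partition function}, Forum Math. Sigma 9 (2021), e46.

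\bibitem[BaBo]{BaBo} R.~Bauerschmidt, T.~Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. 276 (2019), 2582--2588.

\bibitem[B]{B} J.~Bourgain, \emph{On a homogenization problem}, J. Stat. Phys. 172 (2018), 314--320.

\bibitem[BFLLS]{BFLLS} J.~Bricmont, J.-R.~Fontaine, J.~Lebowitz, E.~Lieb, T.~Spencer, \emph{Lattice systems with a continuous symmetry. III}, Comm. Math. Phys. 78 (1981), 545--566.

\bibitem[BFS]{BFS} D.~Brydges, J.~Fr\"ohlich, T.~Spencer, \emph{The random walk representation of classical spin systems and correlation inequalities}, Comm. Math. Phys. 83 (1982), 123--150.

\bibitem[BY]{BY} D.~Brydges, H.-T.~Yau, \emph{Grad $\phi$ perturbations of massless Gaussian fields}, Comm. Math. Phys. 129 (1990), 351--392.

\bibitem[DW]{DW} P.~Dario, W.~Wu, \emph{Massless phases for the Villain model in $d\geq3$}, Ast\'erisque 447 (2024).

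\bibitem[DLP]{DLP} M.~Duerinckx, M.~Lemm, F.~Pagano, \emph{On Bourgain's approach to stochastic homogenization}, arXiv:2406.09909.

\bibitem[FP]{FP} J.~Fr\"ohlich, C.-E.~Pfister, \emph{Spin waves, vortices, and the structure of equilibrium states in the classical XY model}, Comm. Math. Phys. 89 (1983), 303--327.

\bibitem[FSS]{FSS} J.~Fr\"ohlich, B.~Simon, T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. 50 (1976), 79--95.

\bibitem[FS]{FS} J.~Fr\"ohlich, T.~Spencer, \emph{Massless phases and symmetry restoration in abelian gauge theories and spin systems}, Comm. Math. Phys. 83 (1982), 411--454.

\bibitem[GK]{GK} K.~Gawedzki, A.~Kupiainen, \emph{Block spin renormalization group for dipole gas and $(\nabla\phi)^4$}, Ann. Physics 147 (1983), 198--243.

\bibitem[G]{G} A.~Guth, \emph{Existence proof of a nonconfining phase in four-dimensional $U(1)$ lattice gauge theory}, Phys. Rev. D 21 (1980), 2291--2307.

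\bibitem[KL]{KL} J.~Kim, M.~Lemm, \emph{On the averaged Green's function of an elliptic equation with random coefficients}, Arch. Ration. Mech. Anal. 234 (2019), 1121--1166.

\bibitem[KP]{KP} R.~Koteck\'y, D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986), 491--498.

\bibitem[R]{R} D.~Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem[S]{S} L.~L.~Salcedo, \emph{Representation of complex probabilities}, J. Math. Phys. 38 (1997), 1710--1722.

\end{thebibliography}
\end{document}
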